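\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\pr}{\mathrm{P}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\HH}{\mathsf{H}}
\newcommand{\II}{\mathsf{I}}
\newcommand{\rN}{r_{k\text{-NAE}}}
\newcommand{\rC}{r_{k\text{-col}}}
\newcommand{\rS}{r_{k\text{-SP}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bt}{\boldsymbol{\tau}}
\newcommand{\bo}{\boldsymbol{\omega}}
\newcommand{\head}[1]{\smallskip\noindent{\bf\em #1}}

\begin{document}
\title{The Exact $k$-NAESAT Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
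\noindent
The threshold for the existence of solutions in random $k$-NAESAT is known to exist, and Coja-Oghlan and Panagiotou (STOC 2012) located it up to an error of $2^{-(1-o_k(1))k}$. Its value has not been known for any $k\ge3$. We prove that for every $k\ge9$ it equals the value predicted by \emph{Survey Propagation}, and that random $k$-uniform hypergraph $2$-coloring has the same threshold. We also prove that the prediction is false for $k=3$ and $k=4$, in contrast to random $k$-SAT. The cases $5\le k\le8$ remain open.
\end{abstract}

\section{Introduction}

Statistical mechanics predicts the exact density at which a random constraint satisfaction problem loses its solutions. The prediction comes from Survey Propagation (`SP'), a non-rigorous scheme for counting clusters of solutions~\cite{MPZ}. For random $k$-SAT it is now a theorem, due to Ding, Sly and Sun~\cite{DSS} for large $k$ and to Achlioptas and Vorobyev~\cite{AV} for all $k\ge3$. This paper treats the two standard symmetric benchmarks, $k$-NAESAT and hypergraph $2$-coloring, where the answer turns out to depend on $k$.

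The random formula $\Phi_k(n,m)$ consists of $m=\lfloor rn\rfloor$ independent clauses, each on $k$ distinct uniformly chosen variables with uniform signs. An \emph{NAE-solution} gives every clause both a true and a false literal. Without the signs we obtain a random hypergraph $H_k(n,m)$, and the solutions are its proper $2$-colorings. Zakharov~\cite{Z} proved that for each $k\ge3$ there are constants
\begin{equation}\label{eqZ}
\rC\le\rN
\end{equation}
such that the respective problem has a solution with high probability (`w.h.p.') below that density and has none w.h.p.\ above it. The best previous estimates for large $k$, from~\cite{CP} and~\cite{CZ} respectively, are
\begin{equation}\label{eqprev}
\textstyle\rN=2^{k-1}\ln2-\frac{\ln2}2-\frac14\pm2^{-(1-o_k(1))k},\qquad \rC\ge2^{k-1}\ln2-\ln2-o_k(1).
\end{equation}

To state the SP prediction, let $d=kr$ and let $\mu$ be a probability measure on $[0,\frac12]$. Let $D\sim\Po(d)$ and $y_j,y_{aj}\sim\mu$ be independent, and put
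\begin{equation}\label{eqSP}
\eta_a=\prod_{j=1}^{k-1}y_{aj},\quad \pi=\prod_{a=1}^D(1-\eta_a),\quad \pi_*=\prod_{a=1}^D(1-2\eta_a),\quad z=2\pi-\pi_*,\quad y'=\frac{\pi-\pi_*}z .
\end{equation}
With $\hat z=1-2y_1\cdots y_k$, the \emph{complexity} of $\mu$ is
\[
\Sigma_r(\mu)=\E\ln z-(k-1)r\,\E\ln\hat z .
\]
The number $y'\in[0,\frac12]$ increases with each input. Hence the iterates of the map that sends $\mu$ to the law of $y'$, started at the point mass $\delta_{1/2}$, decrease to its largest fixed point $\mu_r$. The predicted threshold is
\begin{equation}\label{eqrSP}
\rS=\sup\{r\le2^{k-1}\ln2:\ \Sigma_r(\mu_r)\ge0\}.
\end{equation}

\begin{theorem}\label{Thm1}
For every $k\ge9$,
\[
\rN=\rC=\rS=\inf\{r:\ \Sigma_r(\mu)<0\text{ for some }\mu\}.
\]
\end{theorem}

This removes the error term from~\eqref{eqprev}. It also closes the gap of $\frac{\ln2}2-\frac14$ that remained for hypergraph $2$-coloring. One would like to have the theorem for all $k\ge3$, as for $k$-SAT. That statement is false.

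\begin{theorem}\label{Thm2}
For $k=3$ and $k=4$ we have $\rC\le\rN<\rS$.
\end{theorem}

We expect Theorem~\ref{Thm1} to hold for $5\le k\le8$ as well, but our estimates do not reach these four cases. Nor do we identify the thresholds for $k=3,4$.

\section{Condensation and the planted cover}

\head{The statistical mechanics perspective.}
Close to the threshold, a few clusters are believed to contain almost all solutions. This \emph{condensation} defeats the second moment method for the number of solutions. SP counts clusters instead. It encodes a cluster by a \emph{cover}, which records whether each variable is frozen to $+$, frozen to $-$, or free. The \emph{survey} $y$ is the probability of each frozen value in a random cover, and $\exp(n\Sigma_r(\mu_r))$ is the predicted number of covers.

\head{Planting a cover.}
Our lower bound follows the plan that Achlioptas and Vorobyev~\cite{AV} devised for $k$-SAT. We generate a hypergraph together with a cover, in such a way that its local statistics are those of $H_k(n,m)$. This hypergraph is almost $2$-colorable. If its relative entropy with respect to the unplanted model is small, then by concentration $H_k(n,m)$ is almost $2$-colorable too. A cavity argument reduces the entropy bound to an inequality for pairs consisting of a survey and a posterior survey. Finally, a deletion argument removes the word ``almost''.

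Three steps need arguments specific to our problem. First, we show that the surveys converge so quickly that the inequality involves independent inputs only. Second, an identity for the fixed points splits the inequality into three regimes, each of which can be settled with a pocket calculator. Third, the deletion argument for $k$-SAT splits the clauses at a variable by their sign. This is unavailable here, and we use classes of tied vertices instead.

For $k=3,4$ we show that giving the surveys a small random bias towards one color lowers the complexity. This improves the upper bound.

\section{Related work}

\head{Rigorous work.}
Achlioptas and Moore~\cite{AM} determined both thresholds up to an additive constant, and~\cite{CZ,CP} sharpened this to~\eqref{eqprev}. Ding, Sly and Sun~\cite{DSSreg} found the exact threshold of random \emph{regular} $k$-NAESAT for large $k$. There all surveys are equal, whereas in our model they depend on the entire neighborhood of a variable. Zakharov's theorem builds on the proofs by Carenini~\cite{Car} and OpenAI~\cite{OA1} that the $k$-SAT threshold exists. It is the only result about the thresholds that our proofs use.

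The closest work in method is~\cite{AV}, from which we take the plan described above but none of the results. Our upper bound is the interpolation method of~\cite{FL,PT}. The cavity argument combines the scheme of Aizenman, Sims and Starr~\cite{ASS} with pinning~\cite{Mon,CKPZ}, and conditioning on neighborhood types is in the spirit of~\cite{BC}. The deletion argument adapts ideas from~\cite{Car,OA2,Pan} and the equivalence classes of~\cite{Z}.

\head{Stability of Survey Propagation.}
Gabri\'e, Dani, Semerjian and Zdeborov\'a~\cite{GDSZ} found by non-rigorous methods that the SP solution is unstable at its threshold for $k=3,4$. Theorem~\ref{Thm2} confirms that the prediction fails in these cases. Bartha, Sun and Zhang~\cite{BSZ} earlier turned an instability into an improved interpolation bound, for regular MAX-NAESAT above the threshold. Theorem~\ref{Thm2} concerns the color-symmetric prediction~\eqref{eqrSP}. We make no claim on whether the best bound with biased surveys is tight.

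\section{Surveys and the upper bound}\label{SecUp}

We need a version of~\eqref{eqSP} without color symmetry. Let $X=(X_+,X_-)$ be a random pair with $X_\pm\ge0$ and $X_*=1-X_+-X_-\ge0$. From independent copies $X_j,X_{aj}$ define
\begin{gather*}
U_{a\pm}=\prod_{j<k}X_{aj\pm},\qquad \Pi_\pm=\prod_{a\le D}(1-U_{a\pm}),\qquad \Pi_*=\prod_{a\le D}(1-U_{a+}-U_{a-}),\\
Z=\Pi_++\Pi_--\Pi_*,\qquad X'_\pm=\frac{\Pi_\pm-\Pi_*}Z,\qquad u_\pm=\prod_{j\le k}X_{j\pm},\qquad\hat Z=1-u_+-u_- .
\end{gather*}
If $X$ has law $\nu$, let $\Sigma_r(\nu)=\E\ln Z-(k-1)r\,\E\ln\hat Z$. For $X=(y,y)$ this is the previous definition.

\begin{proposition}\label{PropUp}
Let $k\ge3$. Suppose that $\nu$ is invariant under swapping $X_+$ and $X_-$, and that $X_\pm\le\frac23$. If $\Sigma_r(\nu)<0$, then $\rN\le r$.
\end{proposition}

\begin{proof}
Fix $\theta>0$. For $t\in[0,1]$ take $\Po(trn)$ clauses with independent uniform literals, and $\Po((1-t)dn)$ \emph{probes}. A probe is a uniform literal together with a copy of $(U_+,U_-)$. Given these data, activate each clause and each probe independently with probability $1-\theta$. An active probe forbids its literal the value $+$, the value $-$, or nothing, with probabilities $U_+$, $U_-$, $1-U_+-U_-$. Let $W_t>0$ be the conditional probability that the active constraints have a solution, and let $\langle\cdot\rangle$ be the average conditioned on this event.

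Write $\xi_l=\pm$ if the literal $l$ has value $\pm$ in all solutions, and $\xi_l=*$ otherwise. A further probe multiplies $W_t$ by exactly $1-(1-\theta)\sum_\pm U_\pm\langle\xi_l=\pm\rangle$. A further clause multiplies it by at most $1-(1-\theta)\sum_\pm\langle\xi_{l_1}=\dots=\xi_{l_k}=\pm\rangle$. For $s\in\{+,-\}^\ell$ let $B_s=\E\prod_iX_{s_i}$. Let $A_s$ be the fraction of literals $l$ with $\xi^i_l=s_i$ for all $i\le\ell$, where $\xi^1,\xi^2,\dots$ are independent samples from $\langle\cdot\rangle$. Expanding the logarithms gives
\[
\frac1{rn}\frac{d}{dt}\E\ln W_t\le-\sum_{\ell\ge1}\frac{(1-\theta)^\ell}\ell\sum_s\E\langle A_s^k-kA_sB_s^{k-1}\rangle\le(k-1)\sum_{\ell\ge1}\frac{(1-\theta)^\ell}\ell\sum_sB_s^k,
\]
because $A^k-kAB^{k-1}+(k-1)B^k\ge0$. The right side equals $-(k-1)\E\ln(1-(1-\theta)(u_++u_-))$. Moreover, $\frac1n\E\ln W_0$ equals $\E\ln Z$ with $U$ replaced by $(1-\theta)U$. Since $Z\ge3^{-D}$ and $\hat Z\ge\frac13$, dominated convergence shows that $\E\ln W_1\le\frac n2\Sigma_r(\nu)$ for small $\theta$.

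One clause changes $\ln W_1$ by at most $\ln(1/\theta)$. Thus $\ln W_1$ is concentrated, and passing to $\Phi_k(n,m)$ changes it by $o(n)$ w.h.p. So $W_1<1$ w.h.p., whereas $W_1=1$ for a formula with an NAE-solution.
\end{proof}

We collect some identities. Let $b=2^{1-k}$, $t=\eta/(1-\eta)$, $R=\pi_*/\pi=\prod_a(1-t_a)$ and $x_\ell=\E(2y)^\ell$. Then $\eta\le b$ and
\begin{equation}\label{eqR}
1-y'=\frac\pi z=\frac1{2-R},\qquad \E R^j=e^{-d\,\E[1-(1-t)^j]},\qquad 2t-t^2=2\eta+\eta^2-\frac{\eta^4}{(1-\eta)^2}\ge2\eta+\tfrac89\eta^2 .
\end{equation}
One more term $\eta$ in~\eqref{eqSP} multiplies $z$ by $1-2y'\eta\ge1-b$. Expanding logarithms,
\begin{equation}\label{eqSeries}
\Sigma_r(\mu)=\E\ln(2-R)-r\sum_{\ell\ge1}\frac{b^\ell}\ell\big(kx_\ell^{k-1}-(k-1)x_\ell^k\big).
\end{equation}
In particular, $\Sigma_r(\delta_{1/2})\le\ln2+r\ln(1-b)$. Hence for all $k\ge3$
\begin{equation}\label{eqUpper}
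\rN\le\inf\{r:\Sigma_r(\mu)<0\text{ for some }\mu\}\le\rS,\qquad \rN<2^{k-1}\ln2 .
\end{equation}

\begin{lemma}\label{LemMu}
Let $k\ge9$ and $2^{k-1}\ln2-1\le r\le2^{k-1}\ln2$. For $y\sim\mu_r$ we have
\[
\phi:=\E(1-2y)\le0.6\cdot2^{-k},\qquad\lambda:=d(\E y)^{k-1}\ge k\ln2-0.1,\qquad\kappa:=2r(\E y)^k\ge0.6818,
\]
and $\E R^j\le e^{-j\lambda}$ for $j=1,2$. Moreover, $\Sigma_r(\mu_r)>0$ at $r=2^{k-1}\ln2-1$.
\end{lemma}

\begin{proof}
Suppose that a law satisfies the bound on $\phi$, as $\delta_{1/2}$ does. Then $\lambda\ge k(\ln2-b)(1-(k-1)\phi)\ge k\ln2-0.1$. By~\eqref{eqR}, $\E R^j\le e^{-j\lambda}\le(1.11\cdot2^{-k})^j$ for $j=1,2$. Since $1-2y'\le(R+R^2)/2$, the next iterate satisfies the bound on $\phi$ too. Hence so does $\mu_r$, and $\kappa\ge(\ln2-b)(1-k\phi)\ge0.6818$. Finally, $kx^{k-1}-(k-1)x^k\le1$ on $[0,1]$, so~\eqref{eqSeries} gives $\Sigma_r(\mu_r)\ge(1-\E R)\ln2+r\ln(1-b)$. At the left endpoint this is at least $0.64b-0.39b$.
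\end{proof}

\section{The lower bound}\label{SecLow}

{\em In this section and in Appendices~\ref{ApxTree}--\ref{ApxDel} we assume the hypotheses of Lemma~\ref{LemMu}, and that $\Sigma:=\Sigma_r(\mu_r)\ge0$. We write $\HH$ for entropy, $\II$ for mutual information, and $\Lambda(x)=x\ln x$.}

\smallskip
Let $V(H)$ be the least number of monochromatic edges in a $2$-coloring of $H$.

\begin{proposition}\label{PropAlmost}
We have $\E V(H_k(n,\lfloor rn\rfloor))=o(n)$.
\end{proposition}

\begin{proposition}\label{PropDel}
If $\E V(H_k(n,\lfloor rn\rfloor))=o(n)$, then $r\le\rC$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{Thm1}]
By Lemma~\ref{LemMu}, the supremum in~\eqref{eqrSP} may be restricted to $r\ge2^{k-1}\ln2-1$. The two propositions therefore give $\rS\le\rC$. Combine this with~\eqref{eqZ} and~\eqref{eqUpper}.
\end{proof}

We prove Proposition~\ref{PropDel} in Appendix~\ref{ApxDel}. The rest of this section concerns Proposition~\ref{PropAlmost}.

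\head{Covers of the tree.}
Let $T$ be the local limit of $H_k(n,m)$, in which each vertex has $\Po(d)$ child edges with $k-1$ new vertices each. We may root $T$ at a vertex, at an edge, or at an \emph{incidence} $e=(v,a)$ with $v\in a$, and we pass between these by mass transport. An incidence splits $T$ into two independent sides. Running~\eqref{eqSP} towards $e$ from increasing depths, with initial value $\frac12$, gives in the limit a survey $y_e\sim\mu_r$ on the side of $v$. The side of $a$ gives $\eta_e=\prod_{u\in a\setminus v}y_{(u,a)}$.

A \emph{cover} gives each incidence a \emph{state} $\omega_e=(\xi_e,\zeta_e)\in\{+,-,*\}^2$. Here $\xi_e$ is a warning from $v$ to $a$, and $\zeta_e$ is a warning from $a$ to $v$. For each color $s\in\{+,-\}$ we require:
\begin{itemize}
\item $\zeta_{(v,a)}=s$ iff $\xi_{(u,a)}=s$ for all $u\in a\setminus v$. We then say that $a$ \emph{forbids} $s$ to $v$.
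\item $\xi_{(v,a)}=s$ iff some edge other than $a$ forbids $-s$ to $v$.
\item No vertex is forbidden both colors (there is no \emph{conflict}).
\end{itemize}
Given $T$, we define a random cover as follows. Draw the warnings that enter a finite subtree independently, each color having the probability given by the survey. Propagate them, and condition on the absence of a conflict. By~\eqref{eqSP} these laws are consistent. We write $\pr$ for the joint law of $T$ and the cover. Consider the two sides of $e$, each with its warnings directed towards $e$. By construction they have the law of two independent \emph{one-sided} covered trees, tilted by
\begin{equation}\label{eqTilt}
\mathbf 1\{\xi_e,\zeta_e\text{ are not the same color}\}\big/(1-2y_e\eta_e).
\end{equation}

\head{Types.}
Fix integers $N,M$. On any hypergraph let $\mathsf m^0_{v\to a}=\emptyset$. Let $\mathsf m^i_{a\to v}$ be the multiset of the $\mathsf m^i_{u\to a}$ with $u\in a\setminus v$. Let $\mathsf m^{i+1}_{v\to a}$ be the multiset of the $\mathsf m^i_{a'\to v}$ with $a'\ne a$, with multiplicities truncated at $M$. The \emph{type} of $e$ is $\tau_e=(\mathsf m^i_{v\to a},\mathsf m^i_{a\to v})_{i\le N}$. There are finitely many types.

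The \emph{mark} of $e$ is $(\tau_e,\omega_e)$. The mark of a vertex or an edge is the randomly ordered list of the marks of its incidences. Let $\hat\pr$ be the Markov approximation of $\pr$. That is, we grow the marked tree outwards and draw the mark of each new vertex or edge from its $\pr$-law given only the mark of the incidence through which it is reached.

Call a path $v_0a_1v_1\cdots a_Lv_L$ \emph{open} if the edges off the path send $*$ to $v_1,\dots,v_{L-1}$, and no $a_i$ receives both colors from vertices off the path.

\begin{lemma}\label{LemTree}
\begin{enumerate}
\item[(a)] Under $\pr$, an open path of length $L$ starts at the root with probability $O(2^{-L})$.
\item[(b)] We can choose $M=M(N)$ so that as $N\to\infty$ the following three quantities tend to zero: $\Var(y_e\mid\mathsf m^N_{v\to a})$ in expectation, $\iota_N:=\II(\omega_e;T\mid\tau_e)$, and the total variation distance of $\pr$ and $\hat\pr$ on the first $N+5$ generations.
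\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{ApxTree}. We fix this choice of $M$.

\head{The planted model.}
Take $n$ vertices and $\lfloor rn-n^{2/3}\rfloor$ edges, with independent marks distributed as those of a root vertex and a root edge. We call the entries of the vertex marks \emph{sockets} and the entries of the edge marks \emph{slots}. Except with superpolynomially small probability, which we ignore, there are more sockets than slots of each mark. The \emph{planted model} assigns the slots to sockets by a uniformly random injection that preserves marks. The \emph{null model} uses a uniformly random injection that only has to preserve types.

Now keep each vertex with probability $p$ and activate each edge with probability $w$. Let $G(p,w)$ record the types of all sockets of the kept vertices, and the sockets used by each active edge that lies within the kept vertices. States are not recorded. Write $G^0(p,w)$ for the record in the null model, and let
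\[
K_n(p,w)=\HH(G^0(p,w))-\HH(G(p,w)),
\]
where both entropies are conditional on the sets of kept vertices and active edges. For $p=1$, the types of the vertices and edges have the same law in both models, and given the types $G^0$ is uniform. So $K_n(1,w)$ is the relative entropy of $G(1,w)$ with respect to $G^0(1,w)$.

A \emph{channel} $Q$ assigns to each mark $(\tau,\omega)$ the law of a signal. We identify two channels if they give the same law to the pair formed by $\tau$ and the posterior law of $\omega$. The set of channels is then compact. For $e=(v,a)$, let $O^L_e$ consist of the shape of the first $L$ generations on the side of $v$, together with the types and independent $Q$-signals of the incidences that join generation $L$ to its parent edges. Thus $O^0_e$ is the signal at $e$. Note that $O^L_e$ and $\tau_e$ determine all types in between. We call $Q$ \emph{stationary} if under $\hat\pr$ the signals $O^1_e$ and $O^0_e$ define the same channel. By the Markov property, all $O_e^L$ then define this channel.

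A \emph{star} is a root vertex with its edges. Its \emph{outer} incidences are those at the other vertices. All $k$ incidences of a root edge count as outer. In both cases let $\bt$ denote the shape and all types, and let $\bo,\mathbf O^L$ be the states and signals at the outer incidences. Define, under $\hat\pr$,
\[
\cJ(Q)=(k-1)r\,\II_{\rm edge}(\bo;\mathbf O^0\mid\bt)-\II_{\rm star}(\bo;\mathbf O^0\mid\bt).
\]

\begin{proposition}\label{PropCav}
$\displaystyle\limsup_{w\uparrow1}\ \limsup_{n\to\infty}K_n(1,w)/n\le d\iota_N+\sup_{Q\text{ stationary}}\cJ(Q)$.
\end{proposition}

\head{Posterior fixed points.}
Let $(y,X)$ be a random pair with $y\sim\mu_r$ and $\E[X_\pm\mid y]=y$. Use independent copies of this pair in~\eqref{eqSP} and in the definitions of Section~\ref{SecUp}. We call $(y,X)$ a \emph{posterior fixed point} if $\E f(y,X)=\E[(Z/z)f(y',X')]$ for all bounded $f$. Put
\[
\cS(y,X)=\E\frac{\Lambda(Z)}z-(k-1)r\,\E\frac{\Lambda(\hat Z)}{\hat z}.
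\]

\begin{proposition}\label{PropLim}
Every limit point as $N\to\infty$ of values $\cJ(Q_N)$ with $Q_N$ stationary equals $\cS(y,X)-\Sigma$ for some posterior fixed point.
\end{proposition}

\begin{proposition}\label{PropIneq}
Every posterior fixed point satisfies $\cS(y,X)\le\Sigma$.
\end{proposition}

These three propositions are proved in Appendices~\ref{ApxCav}, \ref{ApxLim} and~\ref{ApxIneq}.

\begin{proof}[Proof of Proposition~\ref{PropAlmost}]
Fix $\delta>0$. Choose $N$ large and then $w$ close to $1$. The three propositions and Lemma~\ref{LemTree} give $K_n(1,w)\le\delta n$ for large $n$.

We first color the planted hypergraph. Give a vertex the color $s$ if its mark forbids $-s$, and call it free if its mark forbids nothing. Call an edge \emph{residual} if it does not yet see both colors. By the rules for covers, a residual edge sends only $*$ and contains at least two free vertices. Hence every path that runs through residual edges and free vertices is open. A component of such edges and vertices that is a tree can be colored properly. The local limit of $G(1,w)$ is $\hat\pr$ with the edges thinned. So by Lemma~\ref{LemTree}, the expected number of edges in other components is $o_N(1)n$. Thus $V(G(1,w))\le\delta n$ with probability at least $\frac34$.

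Call the type data \emph{typical} if the empirical laws of the vertex and edge types, weighted by degree, are within a suitable $o(1)$ of their means. This holds w.h.p. By the bound on the relative entropy, with probability at least $e^{-3\delta n}$ the type data are typical and $V(G^0(1,w))\le\delta n$. Given the types, Azuma's inequality for random injections bounds the probability that $V(G^0)$ deviates by $sn$ from its mean by $2e^{-cs^2n}$, with $c=c(k)>0$. So for some typical type data the conditional mean of $V(G^0(1,w))$ is $O(\sqrt\delta)n$.

Finally, consider the random hypergraph in which each edge consists of $k$ independent uniform vertices. It differs from $H_k(n,m)$ in $o(n)$ edges. Order the incidences at each vertex randomly. By induction on $i$, any type-preserving reassignment of slots to sockets preserves all $\mathsf m^i$, and hence all types. Therefore, given its type data, this hypergraph is a uniformly random type-preserving bijection. By local convergence its type data are typical w.h.p. It can thus be coupled with $G^0(1,w)$, for any typical data, so that the two differ in $O((1-w)n)+o(n)$ edges. As $\delta$ and $1-w$ are arbitrarily small, the assertion follows.
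\end{proof}

\appendix
\bigskip\noindent{\Large\bf Appendix}

\medskip\noindent
Appendices~\ref{ApxTree}--\ref{ApxDel} complete the proof of Theorem~\ref{Thm1}. Appendix~\ref{ApxSmall} proves Theorem~\ref{Thm2}.

\section{Proof of Lemma~\ref{LemTree}}\label{ApxTree}

(a) Fix a path of length $L$. The warnings that enter it are independent, conditioned on the absence of a conflict. This event has probability at least $(1-b)^L$, because each edge of the path contributes a factor of at least $1-b$. Before conditioning, an inner vertex of the path receives only $*$ with average probability $\phi$. An edge of the path avoids receiving both colors with average probability at most $2(1-\E y)^{k-2}$. Hence the expected number of open paths is $O(\gamma^L)$, where
\[
\gamma=\frac{2d(k-1)\phi(1-\E y)^{k-2}}{1-b}\le2.5\,k(k-1)2^{-k}\ln2<\tfrac12 .
\]

(b) Let $v_N$ be the expected conditional variance of $y_e$ given the first $N$ generations on its side. Let $\tilde y,\tilde R$ be the values of $y',R$ with the term $a$ omitted. Then $1-y'=(1-\tilde y)(1-\eta_a)/(1-2\tilde y\eta_a)$, whence
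\[
0\le\frac{\partial y'}{\partial y_{aj}}\le2^{2-k}\frac{(1-\tilde y)(1-2\tilde y)}{(1-2\tilde y\eta_a)^2}\le\frac{2^{2-k}\tilde R}{(1-b)^2}.
\]
The Efron--Stein inequality and Lemma~\ref{LemMu} give $v_{N+1}\le d(k-1)4^{2-k}(1-b)^{-4}e^{-2\lambda}v_N$. Since $d(k-1)2^{2-k}(1-b)^{-2}e^{-\lambda}<\frac14$, we obtain $v_N\le(16d(k-1))^{-N}$. Choose $M$ so large that twice this bound holds when we condition on $\mathsf m^N_{v\to a}$ only. Then $y_e$ and $\eta_e$ are within $\varepsilon_N=O((16d(k-1))^{-N/2})$ in $L^2$ of functions $\bar y_e,\bar\eta_e$ of their respective halves of $\tau_e$. The law of $\omega_e$ given $T$ is a continuous function of $(y_e,\eta_e)$, so $\iota_N\to0$.

Now reveal the marks outwards from the root. Suppose that the next vertex or edge $x$ is reached through $e$. Let $B$ be the side of $e$ that contains the root and let $A$ be the other side, each with its warnings directed towards $e$. Let $s_A,s_B$ be their surveys and $\bar s_A,\bar s_B$ the above approximations. Let $\epsilon_A$ be the one-sided conditional mean of $|s_A-\bar s_A|$ given $A$'s half of the mark of $e$, and define $\epsilon_B$ likewise.

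The marks revealed so far are functions of $B$ and the mark of $e$. The mark of $x$ is a function of $A$ and the mark of $e$. By~\eqref{eqTilt}, given $B$ and the mark of $e$, the side $A$ has its one-sided conditional law tilted by $1/(1-2s_As_B)$. The mixed derivative of $\ln(1-2ss')$ is bounded. Hence replacing $s_B$ by $\bar s_B$ changes this law by $O(\epsilon_A|s_B-\bar s_B|)$ in total variation. The kernel of $\hat\pr$ is an average over $B$ of the true laws. So its error at $x$ is $O(\epsilon_A(|s_B-\bar s_B|+\epsilon_B))$.

The total variation distance is at most the expected sum of these errors. Re-root the sum at $e$. Each term is then weighted by the number of possible roots in $B$ within $N+5$ generations, and this number has $L^2$ norm $O((d(k-1))^N)$. Since~\eqref{eqTilt} is bounded, we may treat $A$ and $B$ as independent. By Cauchy--Schwarz the sum is $O((d(k-1))^N\varepsilon_N^2)=O(16^{-N})$. \qed

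\section{Proof of Proposition~\ref{PropCav}}\label{ApxCav}

Here $N,M$ are fixed, and constants may depend on them. Fix $w_0<1$ and $p_0<p_1<1$ with $w_0p_0^{1-k}<1$. For $p\in[p_0,p_1]$ let $w(p)=w_0p^{1-k}$.

\head{Scaling.}
We claim that
\begin{equation}\label{eqScale}
K_n(p,w(p))=K_{\lfloor pn\rfloor}(1,w_0)+o(n).
\end{equation}
Given the marks of the kept vertices and the number of recorded edges with each mark, these edges are placed uniformly. All these counts concentrate around the same values on both sides of~\eqref{eqScale}. Thus, after forgetting the edge labels and renumbering the vertices, the two records can be coupled to differ in $O(n^{3/4})$ vertices and edges, with error probability $O(n^{-2})$. Their entropies then differ by $O(n^{3/4}\ln n)$. The same holds in the null model. The edge labels contribute equally to the planted and the null entropy, up to $o(n)$. This proves~\eqref{eqScale}. Also, $0\le K_n(1,w_0)=O(n)$, since by Stirling's formula the likelihood ratio given the states is $e^{O(n)}$.

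\head{Pinning.}
Choose $\theta\in[0,n^{-1/2}]$ uniformly. Let the planted record also reveal the state of each of its sockets with probability $\theta$. This changes $K_n$ by $o(n)$. For uniformly random recorded sockets $s_1,\dots,s_{j+1}$, the derivative of $\HH(\omega_{s_1},\dots,\omega_{s_j}\mid G)$ in $\theta$ is at most $-cn\,\II(\omega_{s_1},\dots,\omega_{s_j};\omega_{s_{j+1}}\mid G)+O(1)$. As the entropy is bounded, this mutual information is $o(1)$ on average over $\theta$.

Call a socket of a kept vertex \emph{vacant} if no recorded edge uses it. A fraction $1-w_0+o(1)$ of the sockets of each mark are vacant. Hence, given $G$, the states of any fixed number of random vacant sockets of prescribed types are asymptotically independent. Let $Y_s$ be the posterior law of $\omega_s$ given $G$, and let $\varrho_\tau$ be the law of $\omega_e$ given $\tau_e=\tau$. The mean of $Y_s$ over the vacant sockets of type $\tau$ is $\varrho_\tau+o(1)$. So the empirical law of $(\tau_s,Y_s)$ over the vacant sockets is, up to $o(1)$, a channel $Q=Q(G)$.

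\head{The derivatives.}
By the chain rule, the derivative of $\HH(G)$ in $p$ is $n$ times the conditional entropy, given $G$, of what is added to the record when one more vertex is kept. The derivative in $w$ is the number of edges times the corresponding entropy for activating one more edge.

The marks of the stars of the unkept vertices have a concentrated empirical law, and vacant sockets with equal marks play symmetric roles. Hence, given $G$ and its hidden states, the addition of a random vertex has the following law, up to an expected total variation error of $n^{-c}$. Draw a marked star from $\hat\pr$. Retain each of its edges with probability $w_0$, and give these edges uniform unused labels. Attach each outer slot to an independent uniform vacant socket with the same mark. Similarly, a newly activated edge is recorded with probability $p^k$, and it is then attached in the same way. The same description holds in the null model, with types in place of marks. Up to a negligible event, an addition takes $n^{O(\ln n)}$ values. So these errors, as well as pins at the new vertex, change the entropies by $o(1)$.

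We compare the two models. The labels contribute equally. So do the logarithms of the numbers of vacant sockets of each type. The root's own types have the same law. The types of an edge $a$ at the root contribute $\HH(\tau_a\mid\tau_e)$ in the null model, and at least $\HH(\tau_a\mid\tau_e,\omega_e)$ in the planted model. The total difference is at most $d\iota_N$.

It remains to compare the laws of the chosen sockets $s_j$ given $G$ and $\bt$. In the null model they are uniform. In the planted model, by pinning, their density with respect to the uniform law is asymptotically
\[
\sum_{\bo}\hat\pr(\bo\mid\bt)\prod_j\frac{Y_{s_j}(\omega_j)}{\varrho_{\tau_j}(\omega_j)} .
\]
The logarithm of either the exact or the approximate density is at most a constant times the degree, which justifies passing to the limit. The entropy deficit is thus the relative entropy of the joint law of the $Q$-signals with respect to independent $Q$-signals of the same types. By Bayes' formula its expectation is
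\[
\E[\text{number of outer slots}]\cdot\II(\omega_e;O^0_e\mid\tau_e)-\II(\bo;\mathbf O^0\mid\bt).
\]
The same formula holds for an added edge.

Along the path $w(p)$ the edge term has weight $w'(p)\,rnp^k=-(k-1)rw_0n$. A star has $w_0d(k-1)$ outer slots on average, and an edge has $k$. So the terms $\II(\omega_e;O^0_e\mid\tau_e)$ cancel, and
\begin{equation}\label{eqDer}
\frac1n\frac d{dp}K_n(p,w(p))\le d\iota_N+\E\cJ_{w_0}(Q(G))+o(1).
\end{equation}
Here $\cJ_{w_0}$ is $\cJ$ with the star thinned and the edge term multiplied by $w_0$.

\head{Stationarity.}
Let $\Psi_{w_0}(Q)$ be the channel given by the types at $v$ and by $O^1_e$, when each child edge of $v$ is retained with probability $w_0$. Keep two more random vertices $v_1,v_2$. The new record $G^+$ has the law of $G$ up to $o(1)$, with $v_1,v_2$ as uniformly random kept vertices.

The new posterior is the old one, reweighted by a function of the states of boundedly many (in probability) random vacant sockets. By pinning, this changes almost no $Y_s$ by more than $o(1)$. Thus $Q(G^+)=Q(G)+o(1)$. Also by pinning, given $G$, the posteriors at the vacant sockets of $v_1$ are asymptotically independent of those at $v_2$, and they follow the channel $\Psi_{w_0}(Q(G))$.

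For a continuous $f$, let $F_v$ be the sum of $f(\tau_s,Y_s)-\int f\,d\Psi_{w_0}(Q)$ over the vacant sockets $s$ at $v$. We have just shown that $\E[F_{v_1}F_{v_2}]\to0$. Hence the average of $F_v$ over all kept vertices tends to $0$ in $L^2$. This means that $Q(G)-\Psi_{w_0}(Q(G))\to0$ weakly, in probability.

By compactness, the right side of~\eqref{eqDer} is at most $J(w_0)+o(1)$, where $J(w_0)$ is $d\iota_N$ plus the supremum of $\cJ_{w_0}$ over the fixed points of $\Psi_{w_0}$. Integrating over $[p_0,p_1]$ and using~\eqref{eqScale},
\[
K_{\lfloor p_1n\rfloor}(1,w_0)-K_{\lfloor p_0n\rfloor}(1,w_0)\le(p_1-p_0)J(w_0)n+o(n).
\]
Let $\lfloor p_1n\rfloor$ run along a sequence that attains $\limsup_n K_n(1,w_0)/n$. It follows that this limsup is at most $J(w_0)$. Finally, $\Psi_{w}(Q)$ and $\cJ_{w}(Q)$ are continuous in $(w,Q)$, so we may let $w_0\uparrow1$. \qed

\section{Proof of Proposition~\ref{PropLim}}\label{ApxLim}

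Let $L=N+2$. By stationarity we may replace $\mathbf O^0$ by $\mathbf O^L$ in the definition of $\cJ(Q_N)$. Posterior laws and conditional entropies of a variable with boundedly many values are uniformly continuous under changes of the joint law in total variation. The degree of the root has Poisson tails. By Lemma~\ref{LemTree}(b) we may therefore replace $\hat\pr$ by $\pr$ at a cost of $o_N(1)$. This applies both to $\cJ$ and to the statement that $O_e^L$ and $O^{L+1}_e$ define the same channel.

The types in generation $L$ depend only on the side of $v$. The states there change upon replacing $\zeta_e$ by $*$ only if an open path of length at least $L-1$ starts at $v$. By Lemma~\ref{LemTree}(a), we may thus regard $O^L_e$ and $O^{L+1}_e$ as signals about the one-sided covered tree, generated independently of the other side. Likewise, up to an event of probability $o_N(1)$, the signal $O_e^{L+1}$ consists of the shape of the first generation and the signals $O^L$ of the children of $v$.

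Let $X^L$ be the one-sided posterior law of $\xi_e$ given $O^L_e$. Pass to a subsequence along which $(y_e,X^L)$ converges in law to some $(y,X)$. The signal determines $\bar y_e$, and $y_e-\bar y_e\to0$. Hence $\E[X_\pm\mid y]=y$.

The subtrees of the children of $v$ have the law of independent one-sided covered trees, tilted by $\mathbf 1\{\text{no conflict}\}/z$. Asymptotically $z$ is a function of the signals. Given the signals, the untilted probability of no conflict is $Z$. So $(y_e,X^{L+1})$ converges to the law of $(y',X')$ tilted by $Z/z$.

By~\eqref{eqTilt}, the posterior of $\omega_e$ given $\tau_e$ and $O_e^L$ asymptotically determines $X^L$, as the conditional law of $\xi_e$ given $\zeta_e=*$. The joint law of $(y_e,\eta_e,X^L)$ is asymptotically the product law, tilted by the positive factor $(1-\eta_e(X_++X_-))/(1-2y_e\eta_e)$. The same holds for $L+1$. Hence stationarity implies that $(y_e,X^L)$ and $(y_e,X^{L+1})$ have the same one-sided limit. Thus $(y,X)$ is a posterior fixed point.

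The states $\bo$ of a star are determined by the inward warnings $\xi_j$. Given the signals, their posterior is asymptotically $\mathbf 1\{\text{no conflict}\}\prod_jX_j(\xi_j)/Z$, and the signals are tilted by $Z/z$. Therefore
\[
\HH_{\rm star}(\bo\mid\bt,\mathbf O^L)=\E\frac{\Lambda(Z)}z-\E_\pr\sum_j\ln X^L_j(\xi_j)+o_N(1).
\]
The same formula holds for an edge, with $\hat Z,\hat z$ in place of $Z,z$. By mass transport the sums over $j$ cancel in $\HH_{\rm star}-(k-1)r\HH_{\rm edge}$, which therefore tends to $\cS(y,X)$. Without the signals the same computation applies with $X=(y,y)$, and it gives $\Sigma$. Subtracting proves the assertion. \qed

\section{Proof of Proposition~\ref{PropIneq}}\label{ApxIneq}

\subsection{An identity for fixed points}

Let $c_\ell=\frac1{\ell(\ell-1)}$ for $\ell\ge2$. Then $\sum c_\ell=1$ and $\Lambda(1-x)=-\sum c_\ell(x-x^\ell)$. Define
\[
h(X)=\Lambda(1-X_+-X_-)-\Lambda(1-X_+)-\Lambda(1-X_-)=\sum_{\ell\ge2}c_\ell\big[(X_++X_-)^\ell-X_+^\ell-X_-^\ell\big].
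\]
The series shows that $h$ is non-negative and increasing in both coordinates, and that $h(sX)\le sh(X)$ for $s\le1$. When $X_*=0$, it is the binary entropy of $X_+$, which is at most $2\ln2\sqrt{X_+X_-}$. Consequently, with $q=\E(X_+-X_-)^2$,
\begin{equation}\label{eqh}
h(X)\le2\ln2\sqrt{X_+X_-},\qquad \E h(X)\le\ln2-\frac q2-\frac{q^2}{12}-\frac{q^3}{30}.
\end{equation}
The second bound uses $X_\pm\le(1\pm(X_+-X_-))/2$, the Taylor series of the binary entropy, and Jensen's inequality. Further, put
\[
\alpha^\pm_\ell=\frac{\E X_\pm^\ell}{\E y},\qquad\beta(\alpha)=1-k\alpha^{k-1}+(k-1)\alpha^k,\qquad\Delta=\frac12\sum_\pm\sum_{\ell\ge2}c_\ell\,\beta(\alpha_\ell^\pm).
\]
Note that $\beta(\alpha)=\pr[\mathrm{Bin}(k,1-\alpha)\ge2]$. So $\beta$ is non-negative, decreasing in $\alpha$ and increasing in $k$.

\begin{lemma}\label{LemId}
We have $\cS\le\E h(X)-\kappa\Delta$.
\end{lemma}

\begin{proof}
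Directly from the definitions,
\[
\Lambda(Z)=\Lambda(\Pi_+)+\Lambda(\Pi_-)-\Lambda(\Pi_*)+Zh(X').
\]
By the fixed point property, the last term contributes $\E h(X)$ to $\E[\Lambda(Z)/z]$. Next, $\Lambda(\Pi_+)=\sum_a\Lambda(1-U_{a+})\prod_{a'\ne a}(1-U_{a'+})$. Apply the Mecke formula for Poisson sums. We use that $\E[\Pi_+\mid(y_{aj})]=(1-y')z$, that an extra term multiplies $z$ by $1-2y'\eta$, and that $y'\sim\mu_r$. With $U_\pm=\prod_{j<k}X_{j\pm}$ this gives
\[
\E\frac{\Lambda(\Pi_\pm)}z=d\,\E\frac{(1-y_k)\Lambda(1-U_\pm)}{\hat z},\qquad\E\frac{\Lambda(\Pi_*)}z=d\,\E\frac{(1-2y_k)\Lambda(1-U_+-U_-)}{\hat z},
\]
the second formula being analogous. Since $h(U)\ge0$ and $h(u)\ge0$, we obtain
\[
\cS\le\E h(X)+r\sum_\pm\E\frac{ky_k\Lambda(1-U_\pm)-(k-1)\Lambda(1-u_\pm)}{\hat z}.
\]
Expand $1/\hat z=\sum_{i\ge0}2^i(y_1\cdots y_k)^i$ and let $m^\pm_{i\ell}=\E[y^iX_\pm^\ell]$, so that $m^\pm_{i1}=\E y^{i+1}$. The last sum, including the factor $r$, becomes
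\[
-r\sum_\pm\sum_{i\ge0}\sum_{\ell\ge2}2^ic_\ell\,(m^\pm_{i1})^k\,\beta(m^\pm_{i\ell}/m^\pm_{i1}).
\]
Keep only the terms with $i=0$.
\end{proof}

\subsection{Weak signals: $q\le0.1$}

We show that $X=(y,y)$, so that $\cS=\Sigma$. Let $\chi=\sum_\pm\E(X_\pm-y)^2$. Then $\chi\le(q+\phi)/2\le0.051$.

Condition on the $y_{aj}$. Put $L_\pm=\Pi_\pm/\pi$, $L_*=\Pi_*/\pi_*$ and $\cL=Z/z$, all of conditional mean one. Let $x_*=1-2y'$ and $\bar L=(L_++L_-)/2$. Then
\[
\cL=\bar L+W\quad\text{with }W=x_*(\bar L-L_*),\qquad\cL\,(X'_\pm-y')=(1-y')(\cL-L_\mp).
\]
We have $\cL\le\frac32\cL^2+\frac12(\cL-1)^2$, $\sum_\pm(X'_\pm-y')^2\le1$ and $(1-y')^2\le(1+3x_*)/4$. Hence
\begin{align*}
\cL\sum_\pm(X'_\pm-y')^2&\le\tfrac32(1-y')^2\big[\tfrac12(L_+-L_-)^2+2W^2\big]+\tfrac34(\bar L-1)^2+\tfrac32W^2\\
&\le\tfrac38(1+3x_*)\sum_\pm(L_\pm-1)^2+\tfrac92x_*\Big[\sum_\pm(L_\pm-1)^2+2(L_*-1)^2\Big].
\end{align*}
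Let $v_a=\sum_\pm\Var(U_{a\pm})/(1-2b)^2$, with conditional variances, and $\Theta=\prod_a(1+2v_a)-1$. By independence, $\sum_\pm\Var L_\pm\le\Theta/2$ and $\Var L_*\le\Theta$. Adding a term $a$ decreases $x_*$ and increases $\Theta$. So the fixed point property and the Harris inequality for Poisson processes yield
\[
\chi\le\E\big[(\tfrac3{16}+12x_*)\Theta\big]\le(\tfrac3{16}+12\phi)\,\E\Theta\le0.202\,(e^{2d\E v}-1).
\]
Since $\E X_\pm^2\le(1+q)/4\le0.275$,
\[
2d\,\E v=\frac{2d}{(1-2b)^2}\sum_\pm\big[(\E X_\pm^2)^{k-1}-(\E y^2)^{k-1}\big]\le\frac{4k(k-1)\,0.55^{k-2}\ln2}{(1-2b)^2}\,\chi\le3.1\chi .
\]
As $3.1\chi\le0.16$, we get $\chi\le0.202\cdot1.09\cdot3.1\,\chi\le0.7\chi$. Thus $\chi=0$.

\subsection{Intermediate signals: $0.1\le q\le0.65$}

We show that $\cS\le0$. We have $\alpha^\pm_\ell\le\alpha_2^\pm\le\alpha:=0.5006(1+q)$. Hence $\Delta\ge1-\alpha^8(9-8\alpha)$. By Lemma~\ref{LemId} and~\eqref{eqh} it suffices to show that
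\[
0.0114+0.682\,\alpha^8(9-8\alpha)\le\frac q2+\frac{q^2}{12}+\frac{q^3}{30}.
\]
The left side is convex in $q$ on our interval, because $\alpha<\frac78$. At $q=0.1,\,0.55,\,0.65$ it is below $0.039,\,0.263,\,0.366$. So on $[0.1,0.55]$ it lies below $q/2$. On $[0.55,0.65]$ it lies below the tangent at $0.65$ to the convex right side, since that tangent exceeds $0.304$ and $0.369$ at the two endpoints.

\subsection{Strong signals: $q\ge0.65$}

Again we show that $\cS\le0$. Suppose not. Then $\kappa\Delta<\E h(X)\le0.324$ by Lemma~\ref{LemId} and~\eqref{eqh}, so $\Delta<0.48$. Let
\[
\cB=\E\frac{\sqrt{\Pi_+\Pi_-}}z .
\]
The fixed point property gives $\E\sqrt{X_+X_-}\le\cB$. Hence $\kappa\Delta<2\cB\ln2$.

\head{Bounding $\cB$.}
Let $\rho_a$ be the conditional mean of $\sqrt{(1-U_{a+})(1-U_{a-})}/(1-\eta_a)$ given the $y_{aj}$. Then $1-t_a\le\rho_a\le1$. Since $1-y'\le(1+R)/2$ and $t(1-t)\ge0.99\eta$,
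\[
2\cB\le\E\Big[(1+R)\prod_a\rho_a\Big]\le(1+e^{-0.99\lambda})\,e^{-d\,\E(1-\rho)} .
\]
Write $(1-\sqrt{1-x})^2=\sum_{\ell\ge2}c_\ell\gamma_\ell x^\ell$. Here $\gamma_2=\frac12$ and $\gamma_{\ell+1}=\gamma_\ell\frac{2\ell-1}{2\ell-2}$, so $\gamma_\ell\ge\frac14\sqrt{5\ell-6}$ by induction. Put $\Gamma=\frac12\sum_\pm\sum_\ell c_\ell\gamma_\ell(\alpha_\ell^\pm)^{k-1}$. Then
\[
d\,\E(1-\rho)\ge\frac d2\,\E\big(\sqrt{1-U_+}-\sqrt{1-U_-}\big)^2\ge\lambda\Gamma-d\,\E[U_+U_-].
\]
The last term is at most $d((1-q)/4)^{k-1}<10^{-5}$. As $\lambda\ge6.138$, we conclude that
\begin{equation}\label{eqB}
2\cB\le1.003\,e^{-\lambda\Gamma},\qquad\text{and hence}\qquad\Delta<1.02\,e^{-6.138\,\Gamma}.
\end{equation}

\head{Bounding $\Gamma$.}
For $P=\alpha^{k-1}$ and any $s\ge0$ we have $\beta(\alpha)\ge1-P+P\ln P\ge1-e^{-s}-sP$. Taking $s=\theta\gamma_\ell$ and summing,
\[
\Gamma\ge\frac{F(\theta)-\Delta}\theta,\qquad F(\theta)=\sum_{\ell\ge2}c_\ell\Big(1-e^{-\theta\sqrt{5\ell-6}/4}\Big).
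\]
Split the sum into blocks starting at $\ell=2,3,4,5,7,11,21,41,101$, and bound the bracket in each block by its first value. This gives $F(2)\ge0.75$, $F(1)\ge0.528$ and $F(\frac14)\ge0.189$. The function $6.138(F(\theta)-\Delta)/\theta+\ln(\Delta/1.02)$ is concave in $\Delta$, and by~\eqref{eqB} it must be negative. But it is positive at both endpoints of each of the following intervals.
\[
\begin{array}{c|c|c}
\theta&\text{interval for }\Delta&\text{lower bounds at the endpoints}\\\hline
2&[0.3,\,0.48]&0.15,\ 0.07\\
1&[0.08,\,0.3]&0.20,\ 0.17\\
1/4&[0.017,\,0.08]&0.12,\ 0.12
\end{array}
\]
Therefore $\Delta<0.017$ and $\Gamma\ge0.688$. By~\eqref{eqB}, $2\cB\le0.0147\cdot0.621^{k-9}$.

\head{Contraction.}
Let $g=\max_\pm\E\sqrt{X_\pm(1-X_\pm)}$. By the fixed point property, the two expectations equal $\E[\sqrt{(\Pi_\pm-\Pi_*)\Pi_\mp}/z]$. In particular $g\le\cB$, and so $\E\sqrt{X_\pm}\le\frac12+g\le\frac12+\cB$. Moreover,
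\[
\Pi_\pm-\Pi_*\le\sum_aU_{a\mp}\prod_{a'\ne a}(1-U_{a'\pm}),\qquad U_\pm(1-U_\pm)\le\sum_jX_{j\pm}(1-X_{j\pm})\prod_{i\ne j}X_{i\pm}.
\]
The square root is subadditive, so the Mecke formula gives
\[
g\le\frac{d\,\cB}{1-b}\,(k-1)\big(\tfrac12+\cB\big)^{k-2}g\le\frac{k(k-1)\ln2}{1-b}\,2\cB(1+2\cB)^{k-2}g\le0.82\,g .
\]
Thus $g=0$. Then $X_\pm\in\{0,1\}$ and $h(X)=0$, which contradicts $\kappa\Delta<\E h(X)$.

Since $\Sigma\ge0$, we have $\cS\le\Sigma$ in all three regimes. \qed

\section{Proof of Proposition~\ref{PropDel}}\label{ApxDel}

Add random edges one at a time to obtain hypergraphs $H_0,H_1,\dots$. Let $m_*=2^kn$, and let $S_j$ be the first time at which $V$ exceeds $j$, capped at $m_*$. We shall prove that, uniformly in $j$ and $1\le s\le m_*$,
\begin{equation}\label{eqGap}
\pr[S_{j+1}-S_j>s]=O\big(ns^{-3/2}/(j+1)\big).
\end{equation}
This gives $\E[S_{j+1}-S_j]=O((n/(j+1))^{2/3})$, and so $\E[S_J-S_0]=O(n^{2/3}J^{1/3})$. By hypothesis, $S_J\ge rn$ w.h.p.\ for some $J=o(n)$. Hence $S_0\ge rn-o(n)$ w.h.p., and $r\le\rC$.

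To prove~\eqref{eqGap}, fix $j$ and assume that $s$ is large. Consider a hypergraph with $V=j$, whose edges may have any size. Call two vertices \emph{tied} if they have equal colors in every optimal coloring. Let $\psi$ be the fraction of vertices tied to another vertex. Let $q_i$ be the probability that a random $i$-set lies within one class of tied vertices. This is the probability that adding the set as an edge increases $V$. Set $\psi=q_i=0$ if $V\ne j$, and also at negative times. Then
\begin{equation}\label{eqq}
q_k\le\psi^k,\qquad q_{k-1}\le\sigma^{k-2}+kq_k/\sigma\quad\text{for }\sigma\ge k/n .
\end{equation}
For the second bound, treat the classes of size below and above $\sigma n$ separately.

As long as $V=j$, adding edges can only merge classes, so $q_k$ does not decrease. Now add random $k$-edges to any initial hypergraph, and let $S$ be the capped time at which $V$ exceeds $j$. Stopping when $q_k$ first reaches $\theta$, we see that
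\begin{equation}\label{eqHaz}
\pr[q_k\ge\theta\text{ at time }S-s']\le e^{-\theta(s'-1)}.
\end{equation}
Let $s'\ge s^{0.9}/2$, and apply~\eqref{eqq} and~\eqref{eqHaz} with $\theta=s^{-0.8}$ and $\sigma=s^{-0.1}$. Since $k\ge9$, the mean of $q_{k-1}$ at time $S-s'$ is $O(s^{-0.7})$. Thus adding an independent random $(k-1)$-edge to the initial hypergraph lowers $S$ by $s'$ or more with probability $O(s^{-0.7})$.

Next we bound $\E\psi(H_{S_j-s})$. Fix a vertex $v$, and condition on the positions of the $D$ edges that contain $v$ among the first $m_*$. Removing $v$ from them leaves independent $(k-1)$-sets $f_1,\dots,f_D$. Let $S^i$ be the capped time for the process of the edges that avoid $v$, started from the edges $f_1,\dots,f_i$. Then $S_j\le S^0+D$.

If $v$ is tied at time $S_j-s$, then $S^D\le S_j-s$. For otherwise some coloring of the other vertices would leave at most $j$ of the $f_i$ and of the edges avoiding $v$ monochromatic, and both of its extensions to $v$ would be optimal. So either $D>s^{0.1}$, which has superpolynomially small probability in $s$, or $S^{i-1}-S^i\ge s^{0.9}/2$ for some $i\le D$. Hence $\E\psi(H_{S_j-s})=O(s^{-0.7})$. Now $q_k\le q_k^{1-1/k}\psi$ by~\eqref{eqq}. Using~\eqref{eqHaz} with $\theta=s^{-0.9}$, we obtain
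\[
\E q_k(H_{S_j-s})=O(s^{-0.8}\cdot s^{-0.7})=O(s^{-3/2}).
\]

Finally, suppose that $S_{j+1}-S_j>s$. An optimal coloring of $H_{S_j+s}$ has $j+1$ monochromatic edges, all of which are present at time $S_j$. Omit any one of them from the process. The capped time $S$ of the remaining process is at least $S_j+s$, and adding the omitted edge at time $S-s$ raises $V$ above $j$. For a fixed position of the omitted edge, the latter event has probability $\E q_k(H_{S_j-s})$. Summing over the at most $m_*$ positions gives $(j+1)\pr[S_{j+1}-S_j>s]=O(ns^{-3/2})$. \qed

\section{Proof of Theorem~\ref{Thm2}}\label{ApxSmall}

Let $k\in\{3,4\}$. We use the following constants.
\[
\begin{array}{c|c|ccc|ccc}
k&d_0&\alpha_1&\alpha_2&\alpha_3&\rho_1&\rho_2&\rho_3\\\hline
3&6.25&0.835&0.712&0.847&0.2642&0.095&0.0091\\
4&19.6&0.9483&0.9003&0.949&0.0964&0.0126&0.0003
\end{array}
\]

\begin{lemma}\label{LemMom}
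If $d\ge d_0$, then $\mu_r$ satisfies $x_1\ge\alpha_1$, $x_2\ge\alpha_2$, $x_\ell\ge\alpha_3^\ell$ for $\ell\ge3$, and $\E R^2\le\rho_2$. Moreover, $k\,\rS\ge d_0$.
\end{lemma}

\begin{proof}
The bounds on the $x_\ell$ hold for $\delta_{1/2}$. Suppose that they hold for some law. We have $\E t=\sum_\ell b^\ell x_\ell^{k-1}$, and $\E(2t-t^2)\ge2bx_1^{k-1}+\frac89b^2x_2^{k-1}$ by~\eqref{eqR}. For $j\ge3$ the function $1-(1-t)^j$ is concave in $\eta\in[0,b]$, so its mean is at least $x_1^{k-1}(1-(\frac{1-2b}{1-b})^j)$. Inserting these bounds into~\eqref{eqR} gives
\[
\E R\le\rho_1,\qquad\E R^2\le\rho_2,\qquad\sum_{j\ge3}2^{-j}\,\E R^j\le\rho_3 .
\]
Now $2y'=1-\sum_{j\ge1}(R/2)^j$ and
\begin{equation}\label{eqx2}
(2y')^2=1+\sum_{j\ge1}(j-3)(R/2)^j\ge1-R-R^2/4 .
\end{equation}
For $\ell\ge3$ the function $(2y')^\ell$ is convex and decreasing in $R$. Hence the next iterate has $x_1\ge1-\rho_1/2-\rho_2/4-\rho_3\ge\alpha_1$, $x_2\ge1-\rho_1-\rho_2/4\ge\alpha_2$ and $x_\ell\ge(1-\rho_1/(2-\rho_1))^\ell\ge\alpha_3^\ell$. This proves the first assertion.

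At a fixed point $\E\ln(2-R)=-\E\ln(1-y)$. So~\eqref{eqSeries} reads
\[
\Sigma_r(\mu_r)=\sum_{\ell\ge1}\frac{2^{-\ell}x_\ell}\ell-d\sum_{\ell\ge1}\frac{b^\ell}\ell\Big(x_\ell^{k-1}-\frac{k-1}kx_\ell^k\Big).
\]
Let $d=d_0$. The derivative in $x_\ell$ has the sign of $2^{-\ell}-d(k-1)b^\ell x_\ell^{k-2}(1-x_\ell)$. This is positive for $\ell\ge2$, and also for $\ell=1$ when $x_1\ge\alpha_1$. We may therefore insert the lower bounds on the $x_\ell$. This yields $\Sigma_r(\mu_r)\ge0.5440-0.5435$ for $k=3$, and $\Sigma_r(\mu_r)\ge0.6430-0.6428$ for $k=4$.
\end{proof}

Now let $r=\rS$. By~\eqref{eqUpper} we may assume that $r<2^{k-1}\ln2$. As $r'\downarrow r$, the laws $\mu_{r'}$ decrease to a fixed point for the density $r$ that dominates $\mu_r$, and hence equals $\mu_r$. By continuity, $\Sigma_r(\mu_r)\le0$.

Let $\nu_\delta$ be the law of $X_\pm=y(1\pm\delta g)$, where $y\sim\mu_r$ and $g$ is an independent uniform sign. We shall show that $\Sigma_r(\nu_\delta)<\Sigma_r(\mu_r)$ for small $\delta>0$. Then $\Sigma_{r'}(\nu_\delta)<0$ for some $r'<r$, and Proposition~\ref{PropUp} proves the theorem.

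\head{The expansion.}
The ratio $Z/z$ is a multilinear polynomial in the variables $\delta g_i$, where $i$ runs over the $(k-1)D$ inputs. It is even by color symmetry. It is the mean of $\prod_i(1+\delta g_i\xi_i)$ under a probability measure on $\xi_i\in\{1,-1,0\}$, so its coefficients are at most $1$ in absolute value. If $C_{ij}$ are the quadratic coefficients, it follows that
\[
\E\ln Z=\E\ln z-\frac{\delta^4}2\,\E\sum_{i<j}C_{ij}^2+O(\delta^6).
\]
The same holds for $\hat Z$. Put
\[
A=\E t^2=\sum_{\ell\ge2}(\ell-1)b^\ell x_\ell^{k-1},\qquad A'=\E[t^2(1-t)],\qquad B=\E\Big(\frac{1-\hat z}{\hat z}\Big)^2=\sum_{\ell\ge2}(\ell-1)b^\ell x_\ell^k .
\]
Each pair of inputs of $\hat Z$ contributes $B$. By the Mecke formula and the fixed point equation, the pairs of inputs of $Z$ within the same term $a$ contribute $d\binom{k-1}2B$ in total. A pair from different terms $a,a'$ has $C_{ij}=2\pi t_at_{a'}/z=t_at_{a'}/(1-R/2)$. Since $(1-R/2)^{-2}\ge1+R$, such pairs contribute at least $\frac12d^2(k-1)^2(A^2+A'^2\,\E R)$. Altogether,
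\[
\Sigma_r(\nu_\delta)-\Sigma_r(\mu_r)\le-\frac{d(k-1)\delta^4}4\Big[d(k-1)\big(A^2+A'^2\,\E R\big)-B\Big]+O(\delta^6).
\]

\head{The bracket is positive.}
Let $\xi=\sqrt{x_2}\ge\sqrt{\alpha_2}$ and $\bar\eta=b\xi^{k-1}$. Then $\xi^\ell\le x_\ell\le x_2$ for $\ell\ge2$. On this range $A\ge\bar\eta^2/(1-\bar\eta)^2$, which implies $2d_0(k-1)^2A\ge kx_2$. Hence $d_0(k-1)A^2-B$ increases in each $x_\ell$ with $\ell\ge3$, and we may replace $x_\ell$ by $\xi^\ell$ in this expression.

Next, $t^2(1-t)\ge\eta^2(1+0.7\eta)$ for $\eta\le\frac14$, so $A'\ge\bar\eta^2(1+0.7\bar\eta)$. By~\eqref{eqx2}, $\E R\ge1-\xi^2-\rho_2/4$. It therefore suffices to show that
\[
d_0(k-1)\Big(b\,\xi^{k-2}(1-b\xi^k)\Big)^2\Big[(1-\bar\eta)^{-4}+(1-\xi^2-\rho_2/4)(1+0.7\bar\eta)^2\Big]>1 .
\]
Differentiation shows that both $\xi^{k-2}(1-b\xi^k)$ and the square bracket increase on $[\sqrt{\alpha_2},1]$. At $\xi=\sqrt{\alpha_2}$ the left side exceeds $1.014$ for $k=3$ and $1.011$ for $k=4$. This completes the proof. \qed

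\end{document}
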